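# Convex polytopes without nets in every dimension d ≥ 4

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $d\ge4$ we construct convex $d$-polytopes all of whose ridge unfoldings overlap. Such polytopes are dense among convex bodies, and the number of pieces needed to unfold them can be linear in the number of facets. With probability tending to one, a random polytope in a standard model has no net. The proofs use no computation.

## 1. Introduction

The dual graph of a convex $d$-polytope $P$ has a node for each facet and an edge for each ridge. A subtree determines a development of its facets into $\mathbb R^{d-1}$, in which facets joined in the tree lie on opposite sides of their common ridge. Call the subtree a *piece* if the developed facets have disjoint interiors. Let $\nu(P)$ be the least number of pieces that partition the facets. Then $P$ *has a net* if $\nu(P)=1$. Dürer's problem, formulated for $d=3$ by Shephard [11], asks whether every convex polytope has a net.

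**Previous results.** For $d=3$, Ghomi [6] proved that every polytope has an affine image with a net. Tarasov [13] and Barvinok–Ghomi [2] disproved the variant in which edges are replaced by geodesic pseudo-edges. In November 2026, Barish [1] refuted the three-dimensional conjecture with a computer-assisted proof. I know that work only through [14], and nothing below depends on it.

For $d\ge4$, Miller and Pak [8] proved that a nonoverlapping unfolding exists if cuts may cross facets. Work on ridge unfoldings has concentrated on regular polytopes. Every unfolding of a cube [3], a simplex or the 4-orthoplex [4] is a net. The higher orthoplexes [4] and the three exceptional regular 4-polytopes [5] each have *some* overlapping unfolding.

To my knowledge, no polytope of dimension $d\ge4$ was known for which *every* unfolding overlaps. Counterexamples do not lift in the obvious way: every pyramid has a net, obtained by folding its sides out from its base.

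**New results.**

**Theorem 1.** *For every $d\ge4$ there is an integer $C_d$ with the following property. Every convex $d$-polytope with $m$ facets is a Hausdorff limit of simple convex $d$-polytopes $P$ that have $C_dm$ facets and satisfy $\nu(P)>m$.*

Thus Dürer's problem has a negative answer in every dimension $d\ge4$. Since $\nu(P)$ is at most the number of facets, the linear bound is optimal up to the constant.

**Theorem 2.** *Let $d\ge4$, let $\xi_1,\dots,\xi_N$ be independent uniform points of the unit ball of $\mathbb R^d$, and put*
$$P_N=\{X:\langle X,\xi_i\rangle\le1\text{ for all }i\}.$$
*There is $c_d>0$ such that, with probability tending to $1$, $P_N$ is a polytope with $\nu(P_N)\ge c_dN^{(d-1)/(d+1)}$.*

The expected number of facets of $P_N$ has the same order [10].

**Method.** Following Tarasov and Barvinok–Ghomi, we use nearly flat caps, on which an unfolding moves each facet by an infinitesimal rigid motion. The new mechanism needs $d\ge4$. A face of $P$ of codimension three then contains two different points, and the relative motion of two parts of the unfolding can have different directions at these points. We replace such a face by a bundle of needle-shaped facets that cannot be pulled apart by any such motion from a prescribed finite list. (Compare the interlocked convex bodies of Snoeyink and Stolfi [12].) We arrange that the list of relevant motions is fixed before the bundles are chosen. A grid of bundles then imposes equations that no spanning tree satisfies. A colouring argument ensures that some grid lies entirely in one locally connected part of the unfolding.

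## 2. Reduction to a linear problem

Throughout, $n=d-1\ge3$. A *family* is a finite set $F$ of affine functions on $\mathbb R^n$. A member is *active* at $x$ if it attains $\max F$ there. Its *cell* is the set where it is active. Two members *touch* if their cells meet.

A subset of $F$ is a *simplex* if its gradients are affinely independent and it is exactly the active set at some point. It is *full* if it has $d$ members. Nonempty subsets of simplices are simplices. A simplex survives small perturbations of $F$. It also survives when a member outside it is replaced by several sufficiently close functions.

A *patch* is a family whose cells all have interior points and which consists of

- $d$ *outer* members, with affinely independent gradients, and
- *inner* members, whose gradients lie in the interior of the convex hull of the outer gradients.

Inner cells are bounded, uniformly under small perturbations. By compactness, a small perturbation creates no new touching pair involving an inner member.

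For affine functions $p,q$ define the vector field
$$[p,q](x)=q(x)\nabla p-p(x)\nabla q .$$
It is bilinear and alternating in $p,q$, and its linear part is skew-symmetric.

A *rooted forest* of a patch is a spanning forest of its touching graph with exactly one outer member, the root, in each tree. If $p_0,\dots,p_m=q$ is the path from the root to $q$, put
$$u_q=q\nabla q+\sum_{i=1}^m[p_{i-1},p_i].$$
The forest is *admissible* if
$$\langle u_q(x)-u_p(x),\nabla q-\nabla p\rangle\ge0\tag{1}$$
whenever $p,q$ lie in the same tree and the active set at $x$ is exactly $\{p,q\}$.

**Theorem 3.** *For every $n\ge3$ there is a patch with no admissible rooted forest.*

We prove this in Sections 3–7. First we deduce Theorems 1 and 2.

Say that $P$ *contains the $\varepsilon$-copy of $F$ over a closed ball $B\subset\mathbb R^n$* if, after a similarity, $P$ is the intersection of the half-spaces $x_d\ge\varepsilon p(x)$, $p\in F$, with half-spaces whose interiors contain the graph of $\varepsilon\max F$ over $B$.

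**Lemma 4.** *Let $F$ be as in Theorem 3. There are $B$, $\varepsilon_0>0$ and a neighbourhood $\mathcal N$ of $F$ such that the following holds. If $P$ contains the $\varepsilon$-copy of $F'\in\mathcal N$ over $B$, with $0<\varepsilon<\varepsilon_0$, then every partition of $P$ into pieces has a piece consisting only of inner facets of this copy.*

*Proof.* For each of the finitely many rooted forests of $F$, choose a triple $(p,q,x)$ violating (1). Let the interior of $B$ contain these points $x$, all inner cells, and an interior point of every cell. Choose $\mathcal N$ so small that these properties persist, with the violations holding uniformly at nearby points, and that no inner member acquires a new neighbour.

Suppose no piece consists only of inner facets. Inner facets are adjacent only to facets of the copy, so each is joined within its piece, through inner facets, to an outer facet. Hence the pieces contain a rooted forest. Take its violating triple $(p,q,x)$, and develop the tree containing $p$ and $q$.

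For $r$ in this tree, let $\Phi_r(y)$ be the developed position of $(y,\varepsilon r(y))$. The affine maps $\Phi_r$ may be taken to preserve orientation. They satisfy
$$D\Phi_r^{\mathsf T}D\Phi_r=I+\varepsilon^2\nabla r\nabla r^{\mathsf T},\qquad \Phi_r=\Phi_s\text{ on }\{r=s\}\text{ for tree edges }rs .$$
The maps $\mathrm{id}+\frac{\varepsilon^2}2u_r$ satisfy the first condition up to $O(\varepsilon^4)$, by skew-symmetry. They satisfy the second exactly, because $u_s-u_r=(s-r)(\nabla r+\nabla s)$. An orientation-preserving isometry is determined by its restriction to a hyperplane, with Lipschitz dependence. After positioning the root, induction along the tree therefore gives
$$\Phi_r=\mathrm{id}+\tfrac{\varepsilon^2}2u_r+O(\varepsilon^4).$$

Put $w=u_q(x)-u_p(x)$. The point $x+\frac{\varepsilon^2}4(u_p(x)+u_q(x))$ has preimage $x+\frac{\varepsilon^2}4w+O(\varepsilon^4)$ under $\Phi_p$, and preimage $x-\frac{\varepsilon^2}4w+O(\varepsilon^4)$ under $\Phi_q$. Since $\langle w,\nabla q-\nabla p\rangle<0$, for small $\varepsilon$ these lie in the interiors of the cells of $p$ and $q$ respectively. So two facets of one piece overlap, a contradiction. ∎

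*Proof of Theorem 1.* For each facet of the given polytope, choose similarity coordinates in which its half-space is $x_d\ge0$ and its relative interior contains $B\times\{0\}$. Replace that half-space by the half-spaces $x_d\ge\varepsilon p(x)$, $p\in F'$. Choose $F'\in\mathcal N$ generically for each facet, so that the result $P$ is simple.

As $\varepsilon\to0$, $P$ tends to the given polytope. For small $\varepsilon$ it contains $m$ copies and has $|F|m$ facets. Lemma 4 gives $m$ different pieces made of inner facets, and the outer facets need at least one more. ∎

*Proof of Theorem 2.* With probability tending to $1$, $P_N$ is bounded. Subtracting a constant from all members of $F$ only translates its copies, so assume $p(0)<-|\nabla p|^2/2-1$ for all $p\in F$.

Put $\varepsilon=N^{-1/(d+1)}$ and write $X=(\varepsilon x,-1+\varepsilon x_d)$. The inequality $x_d\ge\varepsilon p(x)$ becomes $\langle X,\xi(p)\rangle\le1$, where
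$$\xi(p)=\frac{(\varepsilon\nabla p,\,-1)}{1-\varepsilon^2p(0)} .$$
This map sends small fixed neighbourhoods of the members $p\in F$ to disjoint subsets $A_p$ of the unit ball, each of volume of order $\varepsilon^{d+1}=1/N$.

On the graph over $B$ we have $|X+e_d|=O(\varepsilon)$ and $|X|\le1+O(\varepsilon^2)$. If $|\xi|\le1$ and $\langle X,\xi\rangle\ge1$ for such an $X$, then $|X-\xi|^2\le|X|^2-1$ and $|\xi|\ge1/|X|$. So, for a suitable constant $C$, the point $\xi$ lies in
$$\Omega=\{\xi:\ |\xi+e_d|\le C\varepsilon,\ \ 1-C\varepsilon^2\le|\xi|\le1\}.$$
This set has volume $O(1/N)$, and we may assume it contains every $A_p$.

Consider the event that $\Omega$ contains exactly $|F|$ sample points, one in each $A_p$. Its probability is bounded below, and it implies that $P_N$ contains a copy as in Lemma 4. There are at least a constant times $\varepsilon^{-(d-1)}$ disjoint rotated images of $\Omega$. By the multinomial formula, any two of the corresponding events satisfy $\Pr(E\cap E')=(1+o(1))\Pr(E)^2$. By Chebyshev's inequality, a fixed positive fraction of these events occurs with probability tending to $1$. Apply Lemma 4. ∎

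## 3. A colouring lemma and the coarse patch

Condition (1) says nothing about members of different trees. We deal with this by colouring.

Systems of $n$-simplices in $\mathbb R^n$ that are not 2-colourable were constructed by Lee and Nevo [7] for odd $n$. For $n\ge4$, systems of unbounded chromatic number appear in [9]. We need a version with a convex lifting that includes $n=3$, and we prove it directly.

**Lemma 5.** *Let $c\in F$. Let $S,S'\subset F\setminus\{c\}$ have at most $d-2$ members each, and suppose $S\cup\{c\}$ and $S'\cup\{c\}$ are simplices. Then $c$ can be replaced by arbitrarily close functions $c_1,\dots,c_{2d}$ so that the following are simplices:*
$$\{c_1,c_3,\dots,c_{2d-1}\},\qquad S\cup\{c_k,c_{k+1}\},\qquad S'\cup\{c_k,c_{k+1}\}\qquad(1\le k<2d).$$

*Proof.* Let $Q$ and $Q'$ be the sets where the active set is exactly $S\cup\{c\}$ and $S'\cup\{c\}$. They are relatively open faces of the cell of $c$, of dimension at least $1$. Pick $x\in Q$ and $x'\in Q'$, with $x=x'$ if $Q=Q'$, and let $L$ be their affine hull. Neither face lies in $L$, because the line through an edge of a convex polyhedron meets the polyhedron only in that edge.

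Since $n\ge3$, some hyperplane $\{z=0\}$ contains $L$, meets the interior of the cell of $c$, and contains neither $Q$ nor $Q'$. Choose $x^*\notin L$ on this hyperplane and interior to the cell. Choose an affine function $\rho$ with $\rho=1$ on $L$ and $\rho(x^*)=0$. For small $\eta>0$ put
$$c_k=c+\eta kz-\eta^2k^2\rho .$$

Consider the equations $p=c_k$ for $p\in S$, together with $z=(2k+1)\eta\rho$. At $\eta=0$ they are independent and are solved by $x$. So for small $\eta$ they are independent and have a solution near $x$. There $\rho>0$, so the active set is exactly $S\cup\{c_k,c_{k+1}\}$, which is thus a simplex. The same argument applies to $S'$.

At $x^*$ the active set is $\{c_1,\dots,c_{2d}\}$. Now make a much smaller perturbation. Lower the even-indexed functions, and give the odd-indexed ones affinely independent gradients without changing their values at $x^*$. ∎

**Lemma 6.** *There is a family $R$, all of whose cells have interior points, such that every red–blue colouring of $R$ has a monochromatic full simplex.*

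*Proof.* We claim that, in the situation of Lemma 5, $c$ can be replaced by arbitrarily close functions so that the following holds. Every colouring with $S$ red and $S'$ blue has a monochromatic full simplex made of members of $S\cup S'$ and new functions. We use downward induction on $|S|+|S'|$, and begin each case by applying Lemma 5.

Suppose $|S|=|S'|=d-2$. If two consecutive $c_k$ have the same colour, they form a monochromatic full simplex with $S$ or $S'$. Otherwise the colours alternate, and $\{c_1,c_3,\dots,c_{2d-1}\}$ is monochromatic.

Otherwise, by symmetry, assume $|S|<d-2$. For each odd $k$ in turn, apply the induction hypothesis to $c_{k+1}$ with the sets $S\cup\{c_k\}$ and $S'$. Make each replacement small enough to preserve all simplices not containing $c_{k+1}$. In any colouring, either all the odd-indexed $c_k$ are blue, or one is red and the corresponding induction hypothesis applies.

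This proves the claim. Apply it with $F=\{c\}$ and $S=S'=\varnothing$. Every member of the resulting family belongs to a simplex, so its cell has interior points. ∎

**Insertion.** Let $\sigma$ be a full simplex, active at $x_0$, and let $\ell$ be the average of its members. To *insert* a family $G$ into $\sigma$, add the functions
$$\ell(x)+\eta+\eta^3g\big((x-x_0)/\eta^2\big),\qquad g\in G,$$
with $\eta$ small. The function $\max\sigma-\ell$ is bounded above and below by positive multiples of $|x-x_0|$. So the new functions are active only within $O(\eta)$ of $x_0$, and they touch only each other and members of $\sigma$. On $x_0+\eta^2B$, for any prescribed ball $B$, only new functions are active, and their cells there form a scaled copy of those of $G$. All simplices of $G$, and all old simplices other than $\sigma$, persist.

**The coarse patch.** Start with $d$ outer functions forming a full simplex, and insert $R$ into it. Insert $R$ into every full simplex of that copy, and continue until there are $d-1$ generations of copies. Call the full simplices of the last generation *chambers*. Into each chamber insert the *lattice family*
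$$\big\{\langle v,x\rangle-|v|^2/2:\ v\in\{-5,\dots,5\}^n\big\},$$
whose bounded cells are the unit cubes centred at lattice points. Take $B\supset[-5,5]^n$ in these insertions.

Within a chamber we describe positions in the coordinates of its lattice family. Let $\Gamma$ be the square grid graph on $\{-3,\dots,4\}^2\times\{0\}^{n-2}$. Each chamber has its own copy of $\Gamma$.

Finally, perturb all the functions very slightly so that their coefficients are algebraically independent over $\mathbb Q$. Call the resulting patch $V=\{\ell_i:i\in I\}$. It has the following properties.

- **(V1)** Let $\mathrm{In}(\sigma)$ be the set of functions inserted into $\sigma$, at any depth. Its members touch only members of $\sigma\cup\mathrm{In}(\sigma)$.
- **(V2)** For $v\in\Gamma$, the function $\ell_v$ touches only lattice functions $\ell_w$ of the same chamber with $|v-w|_\infty\le1$.
- **(V3)** In each chamber, $\nabla\ell_v=b+ca_v$, where $b$ and $c>0$ do not depend on $v$, and $a_v$ is as close to $v$ as we wish.

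## 4. Generic position

Let $\mathbb R^I$ have the formal basis $\{\mathbf i:i\in I\}$. A *chain* is an element $\omega=\sum_{i<j}\omega_{ij}\,\mathbf i\wedge\mathbf j$ of $\Lambda^2\mathbb R^I$ with integer coefficients. Its *norm* is $\sum|\omega_{ij}|$. Put
$$K_\omega=\sum_{i<j}\omega_{ij}[\ell_i,\ell_j].$$
A flat of codimension two *detects* $\omega$ if it contains two points at which the components of $K_\omega$ normal to the flat are linearly independent.

**Lemma 7.** *Let $\omega\neq0$ be a chain, let $v\ne w$ be in $I$, and let $H=\{\ell_v=\ell_w\}$.*

1. *Some flat detects $\omega$.*
2. *If $\omega\wedge(\mathbf w-\mathbf v)=0$, then $K_\omega$ is normal to $H$ at every point of $H$.*
3. *If $\omega\wedge(\mathbf w-\mathbf v)\ne0$, then some flat contained in $H$ detects $\omega$.*

*Proof.* Let $A$ be the linear part of $K_\omega$, and put $\lambda=\ell_w-\ell_v$.

We first show that $A\nabla\lambda\ne0$. By algebraic independence, it suffices to find one choice of gradients for which this holds. The matrix
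$$A=\sum\omega_{ij}(\nabla\ell_i\nabla\ell_j^{\mathsf T}-\nabla\ell_j\nabla\ell_i^{\mathsf T})$$
is a nonzero polynomial in the gradients, so some choice has $A\ne0$ and $\nabla\lambda\ne0$. Applying an invertible matrix $Q$ to all gradients turns $A\nabla\lambda$ into $QA(Q^{\mathsf T}Q\nabla\lambda)$. The vector $Q^{\mathsf T}Q\nabla\lambda$ ranges over an open set, so it can avoid $\ker A$.

Next let $H'$ be any hyperplane whose normal $a$ satisfies $Aa\neq0$, and along which $K_\omega$ is not everywhere normal. We claim that some flat in $H'$ detects $\omega$.

The function $\langle K_\omega,a\rangle$ has gradient $-Aa$, which is nonzero and tangent to $H'$. So its zero set in $H'$ is a hyperplane $Z$ of $H'$. The tangential part of $K_\omega$ on $H'$ is a nonzero affine field with skew-symmetric linear part. It cannot vanish on all of $Z$, because no skew-symmetric matrix has rank one. Pick $x^1\in Z$ with $K_\omega(x^1)\ne0$. Since $\dim H'\ge2$, there is a hyperplane $X\neq Z$ of $H'$ through $x^1$ that is not parallel to $K_\omega(x^1)$. The point $x^1$ and any $x^2\in X\setminus Z$ show that $X$ detects $\omega$.

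For part 1, apply the claim to a generic hyperplane through a point where $K_\omega\ne0$.

For part 2, $\omega$ is divisible by $\mathbf w-\mathbf v$. So $K_\omega=[\lambda,\zeta]$ for some affine $\zeta$, and this equals $\zeta\nabla\lambda$ on $H$.

For part 3, work in the exterior algebra of the space of affine functions. There $\big(\sum\omega_{ij}\ell_i\wedge\ell_j\big)\wedge\lambda\ne0$, by algebraic independence: it is nonzero when three suitable $\ell_i$ are linearly independent and the rest are zero. Take orthonormal coordinates with $H=\{x_1=0\}$, and expand $\sum\omega_{ij}\ell_i\wedge\ell_j$ using the basis $1,x_1,\dots,x_n$. Some term not involving $x_1$ must occur. The terms involving $x_1$ give fields normal to $H$ along $H$. The others give $[1,x_j]=-e_j$ and $[x_j,x_k]=x_ke_j-x_je_k$, which are tangent to $H$ and linearly independent on it. So the claim applies to $H$. ∎

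Now work in one chamber. For an edge $e=vw$ of $\Gamma$, let $H_e=\{\ell_v=\ell_w\}$. Its normal is $a_w-a_v$. Choose $y\in\mathbb R^n$ near $0$, vectors $E_3,\dots,E_n$ near $e_3,\dots,e_n$, and small numbers $s_j^k$. For $k=1,2$ put
$$x_v^k=a_v+y+\sum_{j=3}^ns_j^kE_j .$$
Let $x_e^k$ be the orthogonal projection of $x_v^k$ onto $H_e$, which is also that of $x_w^k$. Let $E_j^e$ be the component of $E_j$ tangent to $H_e$. Define the planes
$$\Pi_v=\Pi=\{E_3,\dots,E_n\}^\perp,\qquad\Pi_e=\{E_3^e,\dots,E_n^e\}^\perp .$$

The determinants
$$\det\big(K_\omega(x_v^1),K_\omega(x_v^2),E_3,\dots,E_n\big),\qquad\det\big(K_\omega(x_e^1),K_\omega(x_e^2),E^e_3,\dots,E^e_n\big)$$
are polynomials in $(y,E,s)$. By Lemma 7, the first is a nonzero polynomial if $\omega\ne0$, and the second is a nonzero polynomial if $\omega\wedge(\mathbf w-\mathbf v)\ne0$. There are countably many chains, so a generic choice of parameters gives the following for all of them.

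- **(G1)** If $\omega\ne0$, the projections of $K_\omega(x_v^1)$ and $K_\omega(x_v^2)$ to $\Pi_v$ are independent.
- **(G2)** If $\omega\wedge(\mathbf w-\mathbf v)\ne0$, the projections of $K_\omega(x_e^1)$ and $K_\omega(x_e^2)$ to $\Pi_e$ are independent. Otherwise both are multiples of $a_w-a_v$.

Fix such a choice in every chamber.

## 5. A planar lemma

Let $Y\subset\mathbb R^2$ be a finite set with heights $h:Y\to\mathbb R$. Call a subset of $Y$ *exposed* if, for some $\xi\in\mathbb R^2$, it is the set of all maximizers of $\langle\xi,z\rangle-h(z)$ on $Y$. Adding an affine function to $h$ does not change the exposed sets.

**Lemma 8.** *Let $D$ be a convex polygon, and let $Z$ be a nonempty set of points, called pins, in the relative interiors of distinct sides. Let $W\subset\mathbb R^2$ be a subspace orthogonal to all these sides. Let $\mathcal U$ be a finite set of pairs $U=(U^1,U^2)$ of vectors in $\mathbb R^2$. Write $U\sim U'$ if both components of $U-U'$ lie in $W$, and assume that otherwise the two components are linearly independent.*

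*Then there are a finite set $Y$ with $Z\subset Y\subset Z\cup\operatorname{int}D$, heights for which every point of $Y$ is exposed, and $\kappa>0$, with the following property. Suppose $U:Y\to\mathcal U$ and $u:Y\to(\mathbb R^2)^2$ satisfy $|u-U|\le\kappa$, and*
$$\langle u^k(z)-u^k(z'),z-z'\rangle\ge0\qquad(k=1,2)\tag2$$
*for every exposed pair $\{z,z'\}$. Then the values of $U$ at all pins are equivalent.*

*Proof.* *Step 1: the continuous statement.* Suppose $U:Z\cup\operatorname{int}D\to\mathcal U$ itself satisfies (2) for all pairs of points. We show that all its values are equivalent.

Take inequivalent values $U_1,U_2$. If $z$ and $z'$ both lie in the closures of both level sets, then (2) gives $\langle U_1^k-U_2^k,z-z'\rangle=0$ for $k=1,2$. Hence $z=z'$. So the two closures share at most one point.

Remove these finitely many points from $\operatorname{int}D$. The remaining set $D'$ is connected. The closures of the level sets, grouped by equivalence class, partition $D'$ into finitely many relatively closed sets. So all values on $D'$ are equivalent.

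Let $z$ be a pin, and let $s$ be a unit vector along its side. Take two sequences in $D'$ whose directions from $z$ tend to $s$ and $-s$, and on which $U$ has constant values $U_+$ and $U_-$. By (2),
$$\langle U_-^k,s\rangle\le\langle U^k(z),s\rangle\le\langle U_+^k,s\rangle .$$
The outer terms are equal, since $U_+\sim U_-$ and $W\perp s$. So both components of $U(z)-U_+$ are orthogonal to $s$. They are therefore dependent, and $U(z)\sim U_+$.

*Step 2: compactness.* The maps $Z\cup\operatorname{int}D\to\mathcal U$ with inequivalent values at two pins form a compact set in the product topology. By Step 1, each of them violates (2) at some pair, and this is an open condition. So there is a finite set $S$, with $Z\subset S\subset Z\cup\operatorname{int}D$, such that each of them violates (2) at a pair in $S$. We may assume that $S$ is not collinear. There are finitely many maps $S\to\mathcal U$, so for some $\kappa>0$ the violations survive all perturbations of size $\kappa$.

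*Step 3: heights.* Draw all lines through two points of $S$, with equations $\lambda_j=0$. Let $Y$ be the set of vertices of this arrangement in $\operatorname{conv}S$. Then $S\subset Y\subset Z\cup\operatorname{int}D$, because the pins lie on distinct sides. Put $h=\sum|\lambda_j|$. Every point of $Y$ is exposed, and so is the pair of endpoints of every edge of the arrangement in $\operatorname{conv}S$.

The segment between two points of $S$ is a union of such edges. By (2), the component of $u^k$ along the segment is monotone along it. So (2) holds for all pairs in $S$, and Step 2 applies. ∎

## 6. The fine patch

We make the following construction in every chamber, with a common small parameter $\delta>0$. The letter $\alpha$ denotes a vertex or an edge of $\Gamma$. Give each edge $e=vw$ a fixed orientation.

### 6.1 Terminals

Let $\pi$ be the orthogonal projection onto $\Pi$, and put $y_v=\pi(a_v+y)$. These points nearly form a square grid.

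For each edge $e=vw$, choose two circles through $y_v$ and $y_w$ that have all the other $y_u$ strictly outside. Write them as $|z|^2=\theta_e^\pm(z)$, with $\theta_e^\pm$ affine. Then $\theta_e^\pm(y_u)\le|y_u|^2$, with equality exactly for $u\in\{v,w\}$. Let $\Theta$ be the family of all the $\theta_e^\pm$. Its active members at $y_v$ are the $\theta_e^\pm$ with $e\ni v$. On the open segment $(y_v,y_w)$ they are $\theta_e^+$ and $\theta_e^-$. Put
$$J_e=\operatorname{conv}\{\theta_e^+,\theta_e^-\},\qquad\theta_e=\tfrac12(\theta_e^++\theta_e^-),\qquad D_v=\operatorname{conv}\bigcup_{e\ni v}J_e .$$
All functions in $D_v$ agree at $y_v$, so $D_v$ is a polygon. The segment $J_e$ is the side on which the value at $y_w$ is largest. We regard all these as functions on $\mathbb R^n$ by composing with $\pi$.

Replace each lattice function $\ell_u$, $u\in\{-5,\dots,5\}^n$, by the *scaffold functions*
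$$\ell_u+\delta(\theta+\beta),\qquad\theta\in\Theta,\quad\beta\in\{0\}\cup\{\pm x_j-\tfrac14:3\le j\le n\},$$
and give them the *label* $u$. For each vertex $v$ of $\Gamma$ and each edge $e\ni v$, add the *pin* $p_{v,e}=\ell_v+\delta\theta_e$, with label $v$. Keep each non-lattice member $\ell_i$ of $V$, with label $i$.

Call all these functions *terminals*, and let $M$ be their total number over all chambers. **The number $M$ is now fixed.** It depends neither on $\delta$ nor on the meshes chosen next.

### 6.2 Meshes

Consider the polygons of functions
$$G_v=\ell_v+\delta D_v,\qquad G_e=\operatorname{conv}\{\ell_v,\ell_w\}+\delta J_e .$$
Their vertices are scaffold functions. The vector $\nabla(\theta_e^+-\theta_e^-)$ lies in $\Pi$ and is orthogonal to $y_w-y_v$, hence also to $a_w-a_v$. So taking gradients identifies $G_\alpha$ with a polygon parallel to $\Pi_\alpha$, and $G_e$ becomes a *rectangle*. The pins $p_{v,e}$ and $p_{w,e}$ are the midpoints of its short sides.

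For a chain $\omega$, let $U_\alpha(\omega)$ be the pair of projections of $K_\omega(x_\alpha^1)$ and $K_\omega(x_\alpha^2)$ to $\Pi_\alpha$. Let $\mathcal U_\alpha$ be the finite set of these pairs for chains of norm at most $2M+1$.

*Vertices.* By (G1), Lemma 8 applies to the polygon $\nabla D_v$, with pins $\nabla\theta_e$, the set $\mathcal U_v$, and $W=0$. Scaling the resulting set by $\delta$ and translating gives a finite subset of $G_v$, its *mesh*.

*Edges.* Let $\mu_e$ be a multiple of $\theta_e^+-\theta_e^-$ with $|\nabla\mu_e|=|\nabla\ell_w-\nabla\ell_v|$. Parametrize the plane of $G_e$ by
$$(t,s)\longmapsto p_{v,e}+t(\ell_w-\ell_v)+s\mu_e .$$
On gradients this is a similarity. By (G2), Lemma 8 applies to $[0,1]\times[-1,1]$, with pins $(0,0)$ and $(1,0)$, the set $\mathcal U_e$, and $W$ the $t$-axis. Let $Y_e$ be the resulting set. The *mesh* of $G_e$ is the row of $L$ small copies
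$$\tfrac1L\big(Y_e+(m,0)\big),\qquad0\le m<L .$$
Here $L=\lceil C/\delta\rceil$, with $C$ a constant large enough that the copies lie in $G_e$.

Every mesh function that is not a terminal lies in the relative interior of its polygon. Give it the label $v$ if this polygon is $G_v$, or is $G_e$ with $e=vw$. Let $F_0$ consist of all terminals and mesh functions.

The sets and tolerances $\kappa$ supplied by Lemma 8 do not depend on $\delta$. From now on, implied constants may depend on these data and on $M$, but not on $\delta$ or on the choice of a forest.

### 6.3 Which functions touch

Inside the region $\{|x_j|\le\frac14\text{ for }3\le j\le n\}$, define
$$X_v=\{x:\pi x=y_v\},\qquad X_e=\{x\in H_e:\theta_e^+(x)=\theta_e^-(x)\}.$$
These sets are close to the $(n-2)$-cubes of side $\frac12$, parallel to $e_3,\dots,e_n$, centred at $v$ and at the midpoint of $e$. In particular they are pairwise disjoint, and $\pi X_e\subset(y_v,y_w)$. In $V$, only $\ell_v$ is active on $X_v$, and only $\ell_v,\ell_w$ are active on $X_e$. The points $x_\alpha^k$ lie in the relative interior of $X_\alpha$.

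A scaffold function can be active only where each of $\ell_u,\theta,\beta$ is maximal in its own family. On the sets $X_\alpha$ this condition is also sufficient, for small $\delta$. A convex combination of scaffold functions with positive weights is active exactly where all its constituents are. Hence, for small $\delta$:

- **(F1)** A non-terminal function in $G_\alpha$ has cell $X_\alpha$. The functions touching it have label $v$ if $\alpha=v$, and label $v$ or $w$ if $\alpha=vw$. Two touching non-terminals lie in the same mesh.
- **(F2)** The members of $F_0$ active at $x_\alpha^k$ are exactly those in $G_\alpha$.
- **(F3)** If two members of $F_0$ touch and are not both outer, their labels are equal or touch in $V$.

Property (F3) follows from (F1) when one of the functions is a non-terminal. For two terminals it follows by compactness, because a terminal with label $i$ tends to $\ell_i$ as $\delta\to0$.

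### 6.4 Heights

We now perturb $F_0$ so that the mesh functions get cells with interior points. On the mesh of $G_v$, use the heights $h$ from Lemma 8.

On the mesh of $G_e$, normalize the heights of $Y_e$ to vanish at both pins, and repeat them periodically. Add a large multiple of a convex piecewise linear function $\varphi(t)$ that breaks exactly at the multiples of $1/L$. Every exposed subset of one copy is then exposed in the whole mesh. Moreover,
$$|t-t'|\le1/L\quad\text{for any two points in a common exposed set.}\tag3$$
Indeed, suppose $t'-t>1/L$, and shift the two points toward each other by one period. This gives two mesh points with the same sum and a strictly smaller sum of heights, which is impossible.

Add an affine function of $t$ so that the heights of $p_{v,e}$ and $p_{w,e}$ agree with those assigned in $G_v$ and $G_w$. Give all functions outside the meshes height $0$, and subtract one large constant from all mesh heights. Every exposed subset of a mesh is then exposed in $F_0\cap G_\alpha$.

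For small $\eta>0$, let $F_\eta$ consist of the functions $q-\eta h(q)$, $q\in F_0$, omitting those whose cells have empty interior. For $q\in G_\alpha$ we have
$$(q-\eta h(q))(x_\alpha^k+\eta\xi)=\max F_0(x_\alpha^k)+\eta\big(\langle\nabla q,\xi\rangle-h(q)\big).\tag4$$
By (F2), each exposed subset of the mesh is therefore the exact active set at a point that tends to $x_\alpha^k$ as $\eta\to0$. In particular no mesh function is omitted. For small $\delta$ and $\eta$, no non-lattice member of $V$ is omitted either, and $F_\eta$ is a patch.

## 7. Proof of Theorem 3

Fix $\delta$ sufficiently small. Suppose that $F_\eta$ has an admissible rooted forest for a sequence $\eta\to0$. Passing to a subsequence, we may assume that the omitted members and the forest $T$ are always the same. Let $\eta\to0$, and define $u_q$ from $T$ using the unperturbed functions of $F_0$. By compactness, (3) and (4):

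- **(T1)** The ends of each edge of $T$ touch in $F_0$. If both lie in the mesh of $G_e$, their $t$-coordinates differ by $O(\delta)$.
- **(T2)** If $\{p,q\}$ is an exposed pair of the mesh of $G_\alpha$, and $p,q$ lie in the same tree, then (1) holds at $x_\alpha^1$ and $x_\alpha^2$.

We derive a contradiction in four steps.

### Step 1. All meshes of some chamber lie in one tree

Colour each function by its tree. Let $\sigma$ be a simplex that received an insertion in Section 3. By (V1), (F3) and (T1), the path to the root from a function with label in $\mathrm{In}(\sigma)$ meets $\sigma$. So only colours present on $\sigma$ occur inside $\sigma$.

Suppose $\sigma$ carries at least two colours and received a copy of $R$. Call one of these colours red and the others blue. By Lemma 6, some full simplex of that copy carries fewer colours than $\sigma$.

There are $d$ colours initially and $d-1$ generations, so some chamber carries only one colour. We work in this chamber from now on.

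### Step 2. Displacements come from the finite lists

Write $\bar q=\ell_i$ if $q$ has label $i$. Let $p_0,\dots,p_m=q$ be the path from the root to $q$, with labels $i_0,\dots,i_m$, and put
$$\omega_q=\sum_{j=1}^m\mathbf i_{j-1}\wedge\mathbf i_j .$$
By (F1), the label changes only at steps incident with a terminal. The path is simple, so $\omega_q$ has norm at most $2M$. By (F3), $\omega_q$ involves only pairs that touch in $V$.

We claim that
$$u_q=q\nabla q+[\bar q,q]+K_{\omega_q}+O(\delta).\tag5$$
Since $p_0=\bar p_0$, the error in (5) is exactly $\sum_j\Delta_j$, where
$$\Delta_j=[p_{j-1},p_j]+[p_j,\bar p_j]+[\bar p_j,\bar p_{j-1}]+[\bar p_{j-1},p_{j-1}].$$
Such a cyclic sum vanishes when its four functions are collinear. By (F1), the four functions here lie within $O(\delta)$ of one segment between members of $V$. So each $\Delta_j$ is $O(\delta)$.

There are $O(1)$ functions among the terminals and the vertex meshes. So, apart from $O(1)$ steps, the path consists of at most $M$ runs of non-terminals, each within one edge mesh. On a run in $G_e$, write
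$$p_j=\ell_v+t_j\lambda+r_j,\qquad\lambda=\ell_w-\ell_v,\quad r_j=O(\delta).$$
Since $t_j-t_{j-1}=O(\delta)$ by (T1),
$$\begin{aligned}\Delta_j&=[p_{j-1}-\ell_v,\;p_j-\ell_v]\\&=[\lambda,\;t_{j-1}r_j-t_jr_{j-1}]+O(\delta^2)\\&=[\lambda,\;t_jr_j-t_{j-1}r_{j-1}]+O(\delta^2).\end{aligned}$$
The main terms telescope, and the run has $O(1/\delta)$ steps. So each run contributes $O(\delta)$. This proves (5).

### Step 3. The meshes impose exact equations

Let $q$ lie in the mesh of $G_\alpha$, and let $x=x_\alpha^k$. Then $q(x)=\bar q(x)+O(\delta)$. If $q$ has label $v$, then (5) gives
$$u_q(x)-\ell_v(x)\nabla\ell_v=K_{\omega_q}(x)+O(\delta).\tag6$$
For $\alpha=e=vw$, the only mesh function with a different label is $p_{w,e}$. On $H_e$ we have $\ell_w\nabla\ell_w=\ell_v\nabla\ell_v+[\ell_w,\ell_v]$. So (6) holds for this pin too, with $\omega_q$ replaced by $\omega_q+\mathbf w\wedge\mathbf v$, a chain of norm at most $2M+1$.

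We took $\delta$ small, so we may assume that the errors in (6) are below all the tolerances $\kappa$. Project (6) to $\Pi_\alpha$. By (T2) and Step 1, Lemma 8 applies to each vertex mesh and to each copy of $Y_e$.

At a vertex $v$, Lemma 8 and (G1) show that all the pins $p_{v,e}$ have the same chain. Call it $\omega_v$.

Along an edge $e=vw$, consecutive copies of $Y_e$ share a point, so the values at the two ends of the mesh are equivalent. By (G2), the chain
$$\gamma_{vw}=\omega_w-\omega_v-\mathbf v\wedge\mathbf w$$
satisfies $\gamma_{vw}\wedge(\mathbf w-\mathbf v)=0$. Hence
$$\gamma_{vw}=(\mathbf w-\mathbf v)\wedge z_e\quad\text{for some }z_e\in\mathbb R^I.\tag7$$
Both sides change sign when $v$ and $w$ are exchanged, so (7) holds for either orientation.

### Step 4. The equations have no solution

For $i\notin\{v,w\}$, the coordinate $z_e(i)$ is the coefficient of $\mathbf w\wedge\mathbf i$ in $\gamma_{vw}$. So it vanishes unless $\ell_i$ touches $\ell_w$.

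Around a unit square $v_1v_2v_3v_4$ of $\Gamma$, with indices modulo $4$, the definition of $\gamma$ gives
$$\sum_{k}\gamma_{v_kv_{k+1}}=-\sum_k\mathbf v_k\wedge\mathbf v_{k+1}.\tag8$$
Suppose $i$ is not a corner of the square. Comparing the coefficients of $\mathbf v_k\wedge\mathbf i$ in (8), using (7), shows that $z_e(i)$ has the same value on all four sides.

Let $e=vw$ be a side of the central square $\{0,1\}^2\times\{0\}^{n-2}$, and let $i\notin\{v,w\}$. On each side of $e$, take the row of three unit squares leading away from $e$. The two rows share only the vertices $v$ and $w$, so one of them does not have $i$ as a vertex. Moving along that row gives $z_e(i)=z_{e'}(i)$, where $e'$ is a translate of $e$ by three units. By (V2), no member of $V$ touches two grid functions three units apart. Hence $z_e(i)=0$.

It follows that $\gamma_{vw}$ is a multiple of $\mathbf v\wedge\mathbf w$. Apply the boundary map $\partial(\mathbf i\wedge\mathbf j)=\mathbf j-\mathbf i$. If $o$ is the label of the common root, then $\partial\omega_v=\mathbf v-\mathbf o$ for every $v$. So $\partial\gamma_{vw}=0$, and therefore $\gamma_{vw}=0$.

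This holds for all four sides of the central square. The left side of (8) is then zero and the right side is not. This contradiction shows that $F_\eta$ has no admissible rooted forest for small $\eta$. Theorem 3 follows, and with it Theorems 1 and 2. ∎

## 8. Remarks

The hypothesis $d\ge4$ is used in Lemmas 5 and 7, and the argument gives nothing for $d=3$. The constant $C_d$ is very large and comes partly from compactness. I have not estimated it.

The construction leaves two natural questions open for $d\ge4$. Does every *simplicial* $d$-polytope have a net? Does every $d$-polytope have an affine image with a net, as Ghomi proved for $d=3$?

## References

1. R. D. Barish, *Counterexamples to Dürer's conjecture and its flat variants*, Palomar Registry, PALOMAR-2026-11-27-000021 (2026).
2. N. Barvinok and M. Ghomi, *Pseudo-edge unfoldings of convex polyhedra*, arXiv:1709.04944.
3. K. DeSplinter, S. Devadoss, J. Readyhough and B. Wimberly, *Unfolding cubes: nets, packings, partitions, chords*, Electron. J. Combin. 27 (2020), P4.41.
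4. S. Devadoss and M. Harvey, *Unfoldings and nets of regular polytopes*, arXiv:2111.01359.
5. S. Devadoss, M. Harvey and D. Richter, *Unfolding overlaps of the exceptional regular polytopes*, arXiv:2608.30285.
6. M. Ghomi, *Affine unfoldings of convex polyhedra*, Geom. Topol. 18 (2014), 3055–3090.
7. S. Lee and E. Nevo, *On colorings of hypergraphs embeddable in $\mathbb R^d$*, arXiv:2307.14195.
8. E. Miller and I. Pak, *Metric combinatorics of convex polyhedra: cut loci and nonoverlapping unfoldings*, Discrete Comput. Geom. 39 (2008), 339–388.
9. *Polytopes with large transversal ratio*, arXiv:2603.16298.
10. H. Raynaud, *Sur l'enveloppe convexe des nuages de points aléatoires dans $\mathbb R^n$. I*, J. Appl. Probab. 7 (1970), 35–48.
11. G. C. Shephard, *Convex polytopes with convex nets*, Math. Proc. Cambridge Philos. Soc. 78 (1975), 389–403.
12. J. Snoeyink and J. Stolfi, *Objects that cannot be taken apart with two hands*, Discrete Comput. Geom. 12 (1994), 367–384.
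13. A. Tarasov, *Existence of a polyhedron which does not have a non-overlapping pseudo-edge unfolding*, arXiv:0806.2360.
14. E. W. Weisstein, *Shephard's Conjecture*, MathWorld, mathworld.wolfram.com/ShephardsConjecture.html.
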